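\documentclass[]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}

\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Cd#1{(\C^#1,0)}
\def\mc#1{{\mathcal #1}}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\obra}[3]{{\sc #1} {\em #2}. {#3}.}

\title[The number of petals at a multiple fixed point]
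{The number of petals at a multiple fixed point in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a germ of biholomorphism of $\Cd n$ with an isolated fixed point of multiplicity $\mu$ has at least $\mu-1$ disjoint attracting petals, a petal being a parabolic curve whose space of orbits is a whole cylinder. This is the number given by the Leau--Fatou theorem when $n=1$, and it is optimal. For germs tangent to the identity we also show that each connected component of the set of characteristic directions carries petals or a curve of fixed points. Finally, if such a germ has an isolated fixed point and no infinite family of disjoint attracting petals, its formal invariant curves have exactly $\mu-1$ attracting directions in total.
\end{abstract}
\maketitle

\section{Introduction}

Our main result extends to every dimension the count of petals in the flower theorem of Leau and Fatou.

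\begin{Theorem}\label{Theorem1}
Let $F$ be a germ of biholomorphism of $\Cd n$ for which the origin is an isolated fixed point of multiplicity $\mu$. Then $F$ has $\mu-1$ pairwise disjoint attracting petals and $\mu-1$ pairwise disjoint repelling petals. Each of them is tangent to a complex direction, and its orbits approach the origin at a polynomial rate.
\end{Theorem}

The multiplicity $\mu$ is the codimension in $\C\{z\}$ of the ideal generated by the components of $F-\id$. Nothing is assumed about the linear part; one has $\mu\geq2$ exactly when $1$ is an eigenvalue. An attracting petal is a parabolic curve with a coordinate in which $F$ is the translation $t\mapsto t+1$, and whose space of orbits is all of $\C/\Z$ (Definition~\ref{def:petal}). The last condition is what gives a meaning to the count, since one parabolic curve can be cut into as many disjoint ones as we like. In dimension one, a parabolic germ has no more than $\mu-1$ disjoint attracting petals.

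Let us recall the earlier results for $F$ tangent to the identity, $F=\id+P+\cdots$, with $P\neq0$ homogeneous of degree $k+1$. A direction $[v]$ is \emph{characteristic} if $P(v)\in\C v$, and non-degenerate if moreover $P(v)\neq0$. \'Ecalle \cite{Eca} and Hakim \cite{Hak} attach $k$ parabolic curves to each non-degenerate characteristic direction. For generic $P$ there are $((k+1)^n-1)/k$ such directions and $\mu=(k+1)^n$, so their curves are $\mu-1$ in number. Theorem~\ref{Theorem1} says that this number survives every degeneration that keeps the fixed point isolated. For $n=2$, Abate \cite{Aba} obtained $k$ parabolic curves at any isolated fixed point, whereas $\mu-1\geq k^2+2k$.

A second source of parabolic curves is given by formal invariant curves. L\'opez-Hernanz and Sanz S\'anchez \cite{Lop-S} proved that, in the plane, such a curve carries an attracting or a repelling parabolic curve unless it consists of fixed points. The orbits asymptotic to a formal curve were then described in \cite{Lop-R-R-S} and, in any dimension, in \cite{Lop-R-S-V}. When $n\geq3$, each of the two approaches meets an obstacle. Formal invariant curves may not exist \cite{Gom-L,Aba-T}, and the natural blow-ups may fail to produce non-degenerate directions \cite{Mon-R}. We refer to \cite{Lop} for a recent survey, to \cite{Mor} for flowers of reduced germs that fix the coordinate hyperplanes, and to \cite{Bra-M} for quasi-parabolic germs.

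Our second result locates the petals. It does not require the fixed point to be isolated.

\begin{Theorem}\label{Theorem2}
Let $F$ be tangent to the identity of order $k+1$ in $\Cd n$, and let $\Lambda$ be a connected component of its set of characteristic directions. Either some curve of fixed points is tangent to a direction of $\Lambda$, or $F$ has at least $k$ pairwise disjoint attracting petals tangent to directions of $\Lambda$.
\end{Theorem}

This applies to every isolated characteristic direction, however degenerate. For $n=2$, L\'opez-Hernanz and Rosas \cite{Lop-R} proved the alternative for each characteristic direction, with parabolic manifolds in the place of petals. In higher dimension one has to consider components. For the map $(z_1+z_1^2,z_2+z_2^3,z_3+z_3^3)$ all the directions $[0:b:c]$ are characteristic, but only four of them are tangent to convergent orbits.

The third result goes in the direction opposite to \cite{Lop-S}, from the dynamics to the formal curves. If $\G$ is a formal invariant curve, write $F|_\G(s)=s+as^{q_\G+1}+\cdots$ with $a\neq0$, so that $q_\G$ is the number of attracting directions of $F|_\G$.

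\begin{Theorem}\label{Theorem3}
Let $F$ be tangent to the identity in $\Cd n$, with an isolated fixed point of multiplicity $\mu$. If $F$ has no infinite family of pairwise disjoint attracting petals, then it has finitely many formal invariant curves and
$$\sum_\G q_\G=\mu-1.$$
\end{Theorem}

Thus the formal version of the theorem of Camacho and Sad \cite{Cam-S} can fail for such a germ only in the presence of infinitely many petals. As an illustration, let $F$ be the time-one map of the Hamiltonian field of a function $f\in\C\{z_1,z_2\}$ with an isolated critical point of order at least three. All petals lie on $\{f=0\}$, and a branch $\G$ has room for exactly $q_\G$ disjoint attracting ones. So the bound of Theorem~\ref{Theorem1} is attained, and the identity above is Milnor's formula $\mu=2\delta-r+1$ (see \cite{Cam-L-S} for planar foliations). The bound on attracting petals is also attained, for all $n$ and $\mu\geq2$, by $(z_1-z_1^\mu,2z_2,\dots,2z_n)$.

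The proofs use no reduction of singularities. We approximate $F$ by means of a polynomial vector field $X$, and in the place of formal curves we use the solutions of $z'=X(z)$ in a large Hardy field, introduced in section~\ref{sec:definitions}. In section~\ref{sec:petals} we realize such solutions by petals. As in \cite{Hak,Lop-S}, this is done with a contraction in a weighted space of holomorphic functions. The main new tool, in section~\ref{sec:index}, is a topological index for the Hardy field solutions of a system of differential equations. It rests on the work of van der Hoeven \cite{Hoe1,Hoe2} and of Aschenbrenner, van den Dries and van der Hoeven \cite{ADH}. In section~\ref{sec:counting} we show that the non-zero solutions have total index $\mu-1$, while a thin tube around one solution and its time translates has index one. Theorem~\ref{Theorem3} is proved in section~\ref{sec:formal}, and Theorems~\ref{Theorem1} and~\ref{Theorem2} in section~\ref{sec:conclusion}.

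The index has antecedents for a single equation, namely the differential intermediate value theorem and the count of transseries solutions by the Newton degree \cite{Hoe1,Hoe3}. The idea of forcing convergent trajectories by an index computation appears, for real vector fields in dimension three, in Brunella's paper \cite{Bru}.

Let us point out, lastly, that we do not describe all convergent orbits. For $n\geq2$ there may be others, for instance orbits with no tangent direction.

\section{Petals and non-oscillating solutions}\label{sec:definitions}

\begin{definition}\label{def:petal}
An \emph{attracting petal} of $F$ is an injective holomorphic map $\vp:\Omega\to\C^n\setminus\{0\}$, defined on a simply connected domain $\Omega\subset\C^*$, such that
\begin{enumerate}
\item[1.] $\Omega+1\subset\Omega$ and $\bigcup_{j\geq0}(\Omega-j)=\C$;
\item[2.] $F(\vp(t))=\vp(t+1)$ for all $t\in\Omega$;
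\item[3.] $\vp(t)\to0$ as $t\to\infty$ in $\Omega$.
\end{enumerate}
It is \emph{tangent} to $[v]$ if $[\vp(t)]\to[v]$. Petals are \emph{disjoint} if their images are. The \emph{repelling} petals of $F$ are the attracting ones of $F^{-1}$.
\end{definition}

The map $s\mapsto\vp(1/s)$ is a parabolic curve in the sense of \cite{Aba,Lop-S}. For a parabolic germ in one variable, a petal induces an injective holomorphic map from $\C/\Z$ to one of the $\mu-1$ attracting \'Ecalle cylinders. Such a map is onto, so disjoint petals occupy different cylinders.

For every $N$, the Poincar\'e--Dulac normal form provides coordinates in which
\begin{equation}\label{eq:normal}
F=S\circ\Exp X+O(|z|^{N+1}).
\end{equation}
Here $S$ is a diagonal matrix, and $X$ is a polynomial vector field which vanishes at $0$, has nilpotent linear part and is invariant under $S$. When $F$ is tangent to the identity we keep the given coordinates, with $S=I$ and $X$ the $N$-jet of the infinitesimal generator $\log F$. We will use the identity
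\begin{equation}\label{eq:exp}
\Exp X-\id=\Bigl(\int_0^1D\Exp(sX)\,ds\Bigr)X,
\end{equation}
where the matrix in parentheses is unipotent at the origin.

\strut

A \emph{Hardy field} is a field of germs of real functions of $t$ at $+\infty$ which is closed under differentiation. It is ordered by the eventual sign, and its elements have limits in $[-\infty,+\infty]$. We write $\mathbb T^{\rm da}$ for the field of real transseries that satisfy a non-trivial algebraic differential equation over $\R$.

A \emph{pre-$H$-field} is an ordered differential field $L$ with a convex subring $\mc O$, of maximal ideal $\mathfrak o$, such that whenever $g>\mc O$ and $f\in\mc O$ one has $g'>0$ and $f'\in(g'/g)\,\mathfrak o$. A Hardy field, with its ring of bounded germs, is an example. We quote the following results.

\begin{theorem}[van der Hoeven; Aschenbrenner, van den Dries, van der Hoeven]\label{th:hardy}
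There is a Hardy field $H\supset\R(t)$ isomorphic over $\R(t)$ to the ordered differential field $\mathbb T^{\rm da}$. It has these properties:
\begin{enumerate}[(a)]
\item $H$ is real closed, and closed under primitives, exponentials and logarithms of positive elements.
\item A finite system of polynomial equations and inequalities over $H$ in $z,z'$ which has a solution in a pre-$H$-field extension of $H$ has a solution in $H$.
\item Every linear differential operator of positive order over $K=H[i]$ is a product of operators of order one.
\end{enumerate}
\end{theorem}

The field $H$ is constructed in \cite{Hoe2}. Properties (a)--(c) hold because $\mathbb T^{\rm da}$ is Liouville closed, $\omega$-free and newtonian; see \cite{ADH}, Sections 10.5 and 16.2 for (b) and Sections 5.8 and 14.5 for (c). An overview is given in \cite{ADH2}. We fix $H$ and $K$ for the rest of the paper.

A function is \emph{flat} if it is $O(t^{-a})$ for all $a$. If $g\in K$ is bounded, the limit of $g'\,t\log t$ must be zero. Hence
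\begin{equation}\label{eq:derivative}
g=O(1)\Rightarrow g'=o\bigl(1/(t\log t)\bigr),\qquad g=O(t^{-a})\Rightarrow g^{(j)}=O(t^{-a-j}).
\end{equation}
If $u\in K^n$ is bounded and not flat, then $|u|\in H$ and $t|u|'/|u|$ has a finite limit $-\alpha\leq0$. We call $\alpha$ the \emph{exponent} of $u$. The unit vector $u/|u|$ converges, and
\begin{equation}\label{eq:exponent}
|u|=t^{-\alpha+o(1)},\qquad u'=-\alpha u/t+o(|u|/t).
\end{equation}

Complex translations of time are represented by the operators
$$T_cg=\sum_{j=0}^Jg^{(j)}c^j/j!.$$
By (\ref{eq:derivative}), the following holds for bounded $g,h\in K$, uniformly for $|c|\leq2t^{1/2}$. Up to errors $O(t^{-J/2})$ we have $T_c(gh)=T_cg\,T_ch$ and $\partial_cT_cg=T_c(g')$. Moreover, $T_cg$ is flat if $g$ is, and $T_cg=g+o(|g|)$ otherwise. For constants $c,d$ we also have $T_cT_dg=T_{c+d}g+O(t^{-J})$. We always take $J$ so large that the errors depending on it are absorbed by the other ones.

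\begin{definition}
Let $X$ be a polynomial vector field in $\C^n$. A \emph{solution} of $X$ is an element $u\in K^n$ with $u'=X(u)$. An \emph{$R$-solution} is an element $u\in K^n$ of exponent $0<\alpha\leq2n$ with $u'=X(u)+O(t^{-R})$. For bounded $u,v\in K^n$ we write $u\sim_Mv$ if $v=T_cu+O(t^{-M})$ for some $c\in\C$.
\end{definition}

The relation $\sim_M$ is an equivalence. By (\ref{eq:exponent}), an $R$-solution satisfies $|u'|\geq t^{-2n-2}$.

\begin{lemma}\label{lm:triangular}
Let $A$ be a bounded square matrix over $K$. There are a unitary matrix $E$ and a bounded upper triangular matrix $B$ over $K$ such that $AE-E'=EB$. If $w\in K^n\setminus\{0\}$ satisfies $w'=Aw$, the first column of $E$ can be taken to be $w/|w|$.
\end{lemma}

\begin{proof}
Let differential operators act on $K^n$ through $\nabla=d/dt-A$. Given $v\neq0$, write its minimal annihilator as $P_1P_2$ with $P_1$ of order one. Then $P_2v$ spans a $\nabla$-stable line. Passing to successive quotients we obtain a complete stable flag, which may start with any stable line, such as $Kw$. Since $H$ is real closed, the flag has an orthonormal basis $E$. Then $B=E^{-1}(AE-E')$ is upper triangular, and it is bounded by (\ref{eq:derivative}).
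\end{proof}

\section{Petals asymptotic to approximate solutions}\label{sec:petals}

In this section $t=x+iy$ is a complex variable. We work in the convex domains
$$\Omega_T=\{x+iy\,:\,x>\rho(y)\},\qquad\rho(y)=Te^{y^2},$$
which satisfy the first condition of Definition~\ref{def:petal}.

\begin{theorem}\label{th:petal}
Let $F$ be written as in (\ref{eq:normal}) and let $R\geq14n$. Let $u$ be an $R$-solution of $X$ with $Su=u$ and $|u|^N=O(t^{-R})$. Then, for $T$ large, $F$ has an attracting petal $\vp:\Omega_T\to\C^n$ such that
\begin{enumerate}[(i)]
\item $\vp(x+iy)=u(x)+o(|u(x)|)$ as $x\to\infty$, uniformly in $\Omega_T$;
\item $\vp(x+c)=T_cu(x)+O(x^{7n-R})$ for each $c\in\C$.
\end{enumerate}
\end{theorem}

What matters for us is that the loss $7n$ does not depend on $u$ or on $N$.

\begin{remark}\label{rk:disjoint}
By (i), the petal is tangent to the limit direction of $u$ and its orbits have size $j^{-\alpha+o(1)}$. Suppose that petals $\vp,\psi$ satisfy (ii) for $u,v$ with an error $O(x^{-M})$, and that $u\not\sim_Mv$. For all $c,d\in\C$ the germ $x^M|T_cu-T_dv|\in H$ is unbounded, so it tends to infinity. Therefore
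\begin{equation}\label{eq:separated}
j^M|F^j(p)-F^j(q)|\to\infty
\end{equation}
for all points $p=\vp(c)$ and $q=\psi(d)$. In particular the two petals are disjoint.
\end{remark}

We prove Theorem~\ref{th:petal} in three steps.

\strut

{\em Extension to complex time.-} Put $D=\{x>1,\ |y|<\log x\}$, which contains $\Omega_T$ for $T\geq e$.

\begin{lemma}\label{lm:extension}
To each bounded $g\in K$ one can associate an entire function $\wt g$ such that, for every $J$,
$$\wt g(x+c)=\sum_{j<J}g^{(j)}(x)c^j/j!+O(x^{2-J})\qquad(x\to+\infty,\ |c|\leq\log x).$$
Modulo flat functions on $D$, the map $g\mapsto\wt g$ respects constants, sums, products and derivatives.
\end{lemma}

\begin{proof}
Let $\kappa$ be the inverse Fourier transform of a smooth function supported in $[-1,1]$ and equal to $1$ near $0$. It is entire, it satisfies $|\kappa(\zeta)|\leq C_p(1+|\zeta|)^{-p}e^{|\Imag\zeta|}$ for all $p$, and convolution with $\kappa$ reproduces polynomials. Represent $g$ by a bounded $C^1$ function on a half-line $[x_0,\infty)$, extend it by zero, and put $\wt g(t)=\int_\R g(s)\kappa(t-s)\,ds$.

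For large $x$, the difference between $g(s)$ and its Taylor polynomial of degree $J-1$ at $x$ is $O(x^{-J}|s-x|^J)$ for all real $s$. For $|s-x|\leq x/2$ this is Taylor's formula and (\ref{eq:derivative}), and for the other $s$ each term satisfies the bound separately. Integrating against $\kappa(x+c-s)$ gives the expansion. The assertions on constants, sums and products follow from it. Finally, integration by parts shows that $\wt g\,'$ is the convolution of $g'$ with $\kappa$ plus the flat term $g(x_0)\kappa(t-x_0)$.
\end{proof}

In particular, on $D$ the function $\wt g$ is flat if $g$ is, and otherwise $\wt g(x+iy)=g(x)(1+o(1))$. We take $\wt 0=0$, and we extend vectors and matrices entry by entry.

\strut

{\em The linear difference equation.-} Let $\mc B^m_T$ be the Banach space of holomorphic functions on $\Omega_T$ with finite norm $\sup x^m|\xi(t)|$.

\begin{lemma}\label{lm:linear}
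Let $m\in\R$, and let $a$ be a bounded holomorphic function on $D$ whose restriction to the real axis is the sum of an element of $K$ and a flat function. For $T$ large, the equation
$$\xi(t+1)-\exp\Bigl(\int_t^{t+1}a\Bigr)\xi(t)=g(t)$$
is solved by a linear operator $g\mapsto\xi$ from $\mc B^m_T$ to $\mc B^{m-6}_T$, with norm bounded independently of $T$.
\end{lemma}

\begin{proof}
The constants implied by $\lesssim$ do not depend on $T$ or $g$. Since $y^2<\log x$ on $\Omega_T$, we have $e^{C|y|}\lesssim x$ there, for any fixed $C$. Let $A$ be a primitive of $a$. There is $\omega\in H$, with bounded derivative, such that $\Real A(t)=-\omega(x)+O(1+|y|)$. Put $W=\omega-(m-4)\log x$ and assume that $g$ has norm at most one. With $\xi=e^Aw$, the equation becomes
$$w(t+1)-w(t)=h(t),\qquad h(t)=e^{-A(t+1)}g(t),\qquad|h|\lesssim x^{-3}e^{W(x)}.$$
It suffices to find a solution, linear in $h$, with $|w|\lesssim xe^{W(x)}$. The germ $q=xW'$ belongs to $H$, so for $T$ large either $q\leq1$ or $q\geq1$ on $[T,\infty)$. In the first case $e^{W(x+j)}\leq e^{W(x)}(x+j)/x$, and we take $w(t)=-\sum_{j\geq0}h(t+j)$.

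Assume that $q\geq1$. Let $\chi$ be a smooth function equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$. Extend $h_0=\chi(x-\rho(y))\,h$ by zero to $\C$, and put on $\Omega_T$
$$w_0(t)=\sum_{j\geq0}h_0(t-j)-h(t).$$
This smooth function solves the equation, and $|w_0|\lesssim e^{W(x)}$ because $W$ increases. The function $f=\partial h_0/\partial\bar t$ is supported in the strip $\Sigma=\{\rho(y)<x<\rho(y)+1\}$, so that $\partial w_0/\partial\bar t=\sum_{j\in\Z}f(t-j)$. Set $\psi=W\circ\rho$. Since $|\rho'|\lesssim\rho^2$ and $W'$ is bounded,
$$|f(x+iy)|\lesssim e^{\psi(y)}/\rho(y).$$

The function $\psi$ is convex for $T$ large. Indeed, $\psi''=2q(\rho)+4y^2\rho\,q'(\rho)$. If $q'$ is eventually negative then $q$ is bounded, and the second term is small by (\ref{eq:derivative}) and $y^2\leq\log\rho$.

For $\eta\in\R$ let $l(\eta)$ be an integer nearest to $\psi'(\eta)/2\pi$. Writing $\eta=\Imag\tau$, define by an area integral
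$$w_1(t)=\iint_\Sigma f(\tau)\,\frac{2i\,e^{-2\pi i\,l(\eta)(t-\tau)}}{e^{2\pi i(t-\tau)}-1}.$$
By convexity, the exponential in the numerator has modulus
$$e^{2\pi l(\eta)(y-\eta)}\leq e^{\psi(y)-\psi(\eta)+\pi|y-\eta|}.$$
The inverse of the denominator is bounded away from its simple poles, and $\Sigma$ injects into $\C/\Z$. Since $e^{\pi|\eta|}/\rho(\eta)$ is bounded and integrable, the integral converges and $|w_1|\lesssim e^{\psi(y)+\pi|y|}\lesssim xe^{W(x)}$ on $\Omega_T$. As a function of $t$, the kernel is meromorphic and $1$-periodic, with principal part $1/(\pi(t-\tau))$ at $\tau$. Hence $w_1$ is $1$-periodic and $\partial w_1/\partial\bar t=\sum_{j\in\Z}f(t-j)$. The function $w=w_0-w_1$ is the required holomorphic solution.
\end{proof}

\strut

{\em End of the proof of Theorem~\ref{th:petal}.-} As $Su=u$, the matrix $DX(u)$ commutes with $S$. Applying Lemma~\ref{lm:triangular} in each eigenspace of $S$, we get $DX(u)E-E'=EB$ with $E$ commuting with $S$. Let $Q(t)$ be the transition matrix of the system $\xi'=\wt B\xi$ from time $t$ to time $t+1$. Gronwall's lemma on the segment $[t,t+1]$, Lemma~\ref{lm:extension} and (\ref{eq:normal}) give, on $D$,
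$$F(\wt u(t))=\wt u(t+1)+O(x^{-R}),\qquad DF(\wt u(t))\wt E(t)=\wt E(t+1)SQ(t)+O(x^{-R}).$$
The matrix $\wt E$ and its inverse are bounded for large $x$. If we put $\vp=\wt u+\wt E\xi$, the equation $\vp(t+1)=F(\vp(t))$ takes the form
$$\xi(t+1)-SQ(t)\xi(t)=\mc N(t,\xi(t)),$$
where $\mc N$ is holomorphic, $\mc N(t,0)=O(x^{-R})$ and $\partial_\xi\mc N=O(x^{-R}+|\xi|)$.

The matrix $SQ$ is bounded and upper triangular, and its diagonal entries are $\exp\int_t^{t+1}(\log S_{jj}+\wt B_{jj})$. Put $m=R-6n-1$. Using Lemma~\ref{lm:linear} for each row, from the last to the first, we obtain a right inverse $\mc G:(\mc B_T^{R-1})^n\to(\mc B^m_T)^n$ of the left-hand side, with norm bounded independently of $T$. Since $2m\geq R$, the map $\xi\mapsto\mc N(\cdot,\xi)$ from the unit ball of $(\mc B^m_T)^n$ to $(\mc B^{R-1}_T)^n$ has size and Lipschitz constant $O(1/T)$. So for $T$ large $\xi\mapsto\mc G\mc N(\cdot,\xi)$ is a contraction of that ball. Its fixed point yields a solution $\vp=\wt u+O(x^{7n-R})$, which satisfies (i) and (ii).

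It remains to make $\vp$ injective. Choose a coordinate $u_1$ with $|u|=O(|u_1|)$. For $T$ large, the disc of radius $1/x$ around a point of $\Omega_{2T}$ lies in $\Omega_T$. Cauchy's estimate for $\vp-\wt u$ and (\ref{eq:exponent}) give $\vp_1'/\vp_1=-(\alpha+o(1))/x$ on $\Omega_{2T}$. After restricting $\vp$ to a domain with larger $T$, the derivative of $\log\vp_1$ has negative real part on a convex set, so $\log\vp_1$ is injective. Its imaginary part has a limit by (i), so we may also assume that it varies by less than $2\pi$. Then $\vp_1$ is injective. \qed

\section{The index of a system of differential equations}\label{sec:index}

Consider a system $z'=f(z)$, where $f:H^d\to H^d$ is a polynomial map with coefficients in $H$. We wish to define a degree for $z\mapsto f(z)-z'$. The derivation is not a semialgebraic map, so we replace its graph with a larger semialgebraic set.

Evaluating the coefficients at a large real $t$ turns a semialgebraic set $U\subset H^d$ into a semialgebraic set $U_t\subset\R^d$, and similarly for maps. By the Tarski--Seidenberg theorem, a first order statement about ordered fields, with parameters in $H$, holds in $H$ if and only if it holds in $\R$ for all large $t$. We use this transfer without further mention.

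\begin{definition}
An \emph{envelope} is a closed semialgebraic set $C\subset H^d\times H^d$ such that, for every $z\in H^d$, the fibre $C(z)$ is convex and contains $z'$. It \emph{avoids $f$ on} a set $Q$ if $f(z)\notin C(z)$ for all $z\in Q$.
\end{definition}

A finite intersection of envelopes is an envelope. For real $r>0$, the set of pairs $(z,w)$ satisfying the implication $|z|<r\Rightarrow|w|\leq1$ is an envelope, by (\ref{eq:derivative}).

\begin{proposition}\label{pro:envelope}
If a semialgebraic set $Q\subset H^d$ contains no solution of $z'=f(z)$, then some envelope avoids $f$ on $Q$.
\end{proposition}

\begin{proof}
Let $H^\infty$ be the set of germs in $H$ that tend to $+\infty$. For a quotient $g=a/b$ of polynomials in $H[Z_1,\dots,Z_d]$, denote by $g^\partial$ its derivative when the $Z_j$ are treated as constants. Given such a quotient and $h\in H^\infty$, let $C_{a,b,h}$ be the set of pairs $(z,w)$ satisfying
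$$\bigl(b(z)\neq0\ \text{ and }\ g(z)>h\bigr)\ \Longrightarrow\ g^\partial(z)+\sum_jw_j\frac{\partial g}{\partial Z_j}(z)\geq0.$$
This set is closed and has convex fibres. It contains $(z,z')$, because a germ larger than $h$ is increasing. So it is an envelope.

Suppose that no finite intersection of these envelopes avoids $f$ on $Q$. Then, in an ultrapower of the ordered field $H$, there is a point $z^*$ which satisfies the conditions defining $Q$ and such that $(z^*,f(z^*))$ satisfies all the implications above. Let $\mathfrak p\subset H[Z]$ be the ideal of $z^*$, and let $\delta$ be the derivation of $H[Z]_{\mathfrak p}$ which extends that of $H$ and has $\delta Z_j=f_j$. For $g\in H[Z]_{\mathfrak p}$ and $h\in H^\infty$ we have
\begin{equation}\label{eq:increasing}
g(z^*)>h\ \Longrightarrow\ (\delta g)(z^*)\geq0.
\end{equation}
If $a\in\mathfrak p$ and $\delta a\notin\mathfrak p$, then $g=2t-3a/\delta a$ contradicts (\ref{eq:increasing}), since $g(z^*)=2t$ and $(\delta g)(z^*)=-1$. Hence $\delta\mathfrak p\subset\mathfrak p$, and $\delta$ induces a derivation of the ordered field $L=H(z^*)$ for which $(z^*)'=f(z^*)$.

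The set $\mc O=\{a\in L:|a|<h\text{ for all }h\in H^\infty\}$ is a convex subring of $L$, and $\mc O\cap H$ is the ring of bounded germs. Let $g>\mc O$, and choose $h\in H^\infty$ with $g>h$. Applying (\ref{eq:increasing}) to $g/\sqrt h$ we get $g'/g\geq h'/2h>0$. If $a\in\mc O$, applying it to $\log\log h\pm a$ we get
$$|a'|\leq\frac{h'}{h\log h}\leq\frac{2}{\log h}\,\frac{g'}{g}.$$
Thus $L$ is a pre-$H$-field extension of $H$. By Theorem~\ref{th:hardy}(b) there is a solution in $Q$, contrary to the hypothesis.
\end{proof}

We recall the degree of convex-valued maps \cite{Cel-L}. Let $V\subset\R^d$ be bounded and open. Let $G$ be a set-valued map on $\overline V$ with compact graph and non-empty convex values in $\R^d$, such that $0\notin G(z)$ for $z\in\partial V$. There are continuous maps whose graphs lie arbitrarily close to that of $G$, and those close enough have a common Brouwer degree, $\deg(G,V)$. This degree has the excision and additivity properties. It is unchanged if $G$ is replaced by a smaller map of the same kind, for instance by a continuous selection.

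Call an open semialgebraic set $U\subset H^d$ \emph{admissible} if it lies in a ball of real radius and its boundary contains no solution. By Proposition~\ref{pro:envelope} there is an envelope $C$ which is bounded over $\overline U$ and avoids $f$ on $\partial U$. All the fibres of $C$ are non-empty, so the same holds for $C_t$ when $t$ is large. We define
$$\ind(U)=\deg(f_t-C_t,U_t),$$
regarded as a germ of an integer-valued function of $t$; it will be constant in all the cases we meet. Comparing two envelopes with their intersection, we see that it does not depend on $C$.

\begin{lemma}\label{lm:additive}
Let $U,U_1,\dots,U_m$ be admissible, with $m\geq0$. Assume that the set of solutions in $U$ is the disjoint union of the sets of solutions in the $U_j$. Then $\ind(U)=\sum_j\ind(U_j)$. In particular, an admissible set of non-zero index contains a solution.
\end{lemma}

\begin{proof}
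Let $Q$ be the union of all the boundaries and of the set where the characteristic function of $U$ differs from the sum of those of the $U_j$. It contains no solution, so we may compute all the indices with one envelope that avoids $f$ on $Q$. By excision we can then replace each $U_j$ by $(U\cap U_j)\setminus\bigcup_{l\neq j}\overline{U_l}$. These sets are disjoint and contain all the zeros of $f-C$ in $U$.
\end{proof}

From now on we identify $K^n$ with $H^{2n}$, and $f=X$ is a holomorphic polynomial vector field. A semialgebraic subset of $\C^n$ and its extension to $K^n$ are denoted by the same letter.

\begin{lemma}\label{lm:chart}
Let $\Delta\Subset\Delta'$ be open balls or polydiscs in $\C^n$. Let $\Psi:K^n\to K^n$ be a polynomial map over $K$ such that $\Psi_t$ is injective on $\Delta'$ for large $t$. Write $\xi'=Y(\xi)$, with $Y=(D\Psi)^{-1}(X\circ\Psi-\Psi^\partial)$, for the system obtained by putting $z=\Psi(\xi)$. If $|Y|\geq1/(3t)$ on $\partial\Delta$, then $\Psi(\Delta)$ is admissible, and its index is the number of zeros of $Y_t$ in $\Delta$, counted with multiplicity.
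\end{lemma}

\begin{proof}
By (\ref{eq:derivative}), we define an envelope by requiring
$$|D\Psi(\xi)^{-1}(w-\Psi^\partial(\xi))|\leq1/(t\log t)$$
whenever $z=\Psi(\xi)$ with $\xi\in\Delta'$. It avoids $X$ on $\Psi(\partial\Delta)$, so there are no solutions there. It has the continuous selection $\Psi^\partial\circ\Psi^{-1}$, and $X-\Psi_t^\partial\circ\Psi_t^{-1}$ is the image of the vector field $Y_t$ under the biholomorphism $\Psi_t$.
\end{proof}

\section{Counting solutions}\label{sec:counting}

In this section $X$ is a polynomial vector field in $\C^n$ which vanishes at the origin and has nilpotent linear part.

\begin{lemma}\label{lm:ball}
\begin{enumerate}[(a)]
\item A non-zero solution $u$ that tends to $0$ is not flat, and its exponent satisfies $\alpha\leq2n$. If moreover $|u|^\nu=O(|X(u)|)$, then $\alpha(\nu-1)\geq1$.
\item Suppose that $0$ is an isolated zero of $X$ of multiplicity $\mu$. There is an admissible set of index $\mu-1$ whose solutions are exactly the non-zero solutions that tend to $0$. Their exponents are larger than $1/\mu$.
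\end{enumerate}
\end{lemma}

\begin{proof}
Take linear coordinates in which $X_j=\epsilon_jz_{j+1}+O(|z|^2)$, where $\epsilon_j\in\{0,1\}$ and $\epsilon_n=0$.

(a) Put $\varrho=\max_j|u_j|^{1/(n+j)}\in H$. Then $u_j'=O(\varrho^{n+j+1})$ for all $j$. Using the index at which the maximum is attained, we get $\varrho'=O(\varrho^2)$, so $1/\varrho=O(t)$. Since $|u|\geq\varrho^{2n}$, the first claim follows. The second one follows from $X(u)=u'=O(|u|/t)$.

(b) Let $\Delta$ be a ball centred at $0$ whose closure contains no other zero of $X$. A solution in $\overline\Delta$ converges to a zero of $X$, hence to $0$. By Lemma~\ref{lm:chart} with $\Psi=\id$, we have $\ind(\Delta)=\mu$. The substitution $z_j=t^{-4n-2j}\xi_j$ gives
$$\xi_j'=(4n+2j)\xi_j/t+O(t^{-2})$$
for bounded $\xi$. By the same lemma, the set $U_0=\{|\xi_j|<1\text{ for all }j\}$ has index one. By (a), its only solution is $0$. Then $\Delta\setminus\overline{U_0}$ has index $\mu-1$ by Lemma~\ref{lm:additive}. Finally, the ideal generated by the components of $X$ contains the $\mu$-th power of the maximal ideal, so (a) applies with $\nu=\mu$.
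\end{proof}

The next statement is the reason why a single solution cannot absorb more than one unit of the index. No non-degeneracy assumption is needed.

\begin{proposition}\label{pro:tube}
Let $M\geq10n$ and let $u$ be a $3M$-solution of $X$. There is an admissible set $U(u,M)$ of index one such that
\begin{enumerate}[(a)]
\item every $v\sim_{M+5n}u$ belongs to $U(u,M)$;
\item every solution $v\in U(u,M)$ satisfies $v\sim_{M-5n}u$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $u''=DX(u)u'+O(t^{-3M})$ and $|u'|\geq t^{-2n-2}$. Adding to $DX(u)$ a matrix of rank at most one and of size $O(t^{-2M})$, we get a matrix $A$ with $u''=Au'$. Lemma~\ref{lm:triangular} gives $AE-E'=EB$, the first column of $E$ being $u'/|u'|$.

For $j=2,\dots,n$, one of the two choices $m_j\in\{M+3j,\,M+3j+1\}$ makes $b_j=B_{jj}+m_j/t$ satisfy $|b_j|\geq1/(2t)$. Put also $b_1=-1/(2t)$, and define
$$\Psi(\xi)=T_cu+(T_cE)\,\eta,\qquad c=t^{1/2}\xi_1,\qquad\eta=(0,t^{-m_2}\xi_2,\dots,t^{-m_n}\xi_n).$$
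Let $\Delta$ and $\Delta'$ be the polydiscs of radii $1$ and $2$, and set $U(u,M)=\Psi(\Delta)$. All the estimates below are uniform in $\xi\in\Delta'$.

With respect to the variables $(|u'|c,\eta_2,\dots,\eta_n)$, which range over a convex set, the differential of $\Psi$ is $E+o(1)$. So for large $t$ the map $\Psi_t$ is bi-Lipschitz in these variables, with constants close to one. For a constant $c\in\C$, the point $(|u'|c,0)$ is at distance at least $t^{-M-3n-1}$ from the boundary of the polydisc that corresponds to $\Delta$, and its image is $T_cu$. As $5n>3n+1$, this proves (a).

Let us compute the transformed system. Since $\eta=O(t^{-M})$, the properties of $T_c$ give
\begin{align*}
X(\Psi)&=T_c(u')+T_c(AE)\,\eta+O(t^{-2M}),\\
\partial_c\Psi&=(T_cE)\bigl(T_c(|u'|)\,e_1+O(t^{-M})\bigr),
\end{align*}
where $e_1=(1,0,\dots,0)$. On the other hand, the derivative of $z=\Psi$ is
$$z'=T_c(u')+T_c(E')\,\eta+c'\,\partial_c\Psi+(T_cE)\,\eta'.$$
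After multiplying by the bounded matrix $(T_cE)^{-1}$, the system $z'=X(z)$ reads
$$c'\bigl(T_c(|u'|)\,e_1+O(t^{-M})\bigr)+\eta'=(T_cB)\,\eta+O(t^{-2M}).$$
Its first row gives
\begin{equation}\label{eq:c}
c'=O(t^{2n+2-M}),
\end{equation}
and then the other rows give
$$\eta_j'=\sum_{l\geq j}T_c(B_{jl})\,\eta_l+O(t^{2n+2-2M}).$$
Now $m_l-m_j\geq2$ for $l>j$, and $m_j+2n+2-2M\leq5n+3-M\leq-2$. Moreover $T_c(B_{jj})-B_{jj}=o(|b_j|)$, because $B_{jj}=O(|b_j|)$. In the variables $\xi$ the system is therefore
$$\xi_j'=b_j\,(\xi_j+o(1)),\qquad j=1,\dots,n.$$
By Rouch\'e's theorem and Lemma~\ref{lm:chart}, $U(u,M)$ is admissible and has index one.

For a solution $v\in U(u,M)$, integration of (\ref{eq:c}) gives $c=c_0+O(t^{2n+3-M})$ with $c_0\in\C$. Hence $v=T_{c_0}u+O(t^{2n+3-M})$, which proves (b).
\end{proof}

\begin{proposition}\label{pro:count}
Let $U$ be an admissible set of constant index $p\geq0$, and let $\mc S$ be its set of solutions. Assume that the elements of $\mc S$ have exponents in $(0,2n]$, and that $\mc S$ contains every solution $v=u+o(|u|)$ with $u\in\mc S$. Let $m(M)$ be the number of classes of $\mc S$ modulo $\sim_M$.
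\begin{enumerate}[(a)]
\item If $M\geq5n$ and $m(M)=m(M+10n)<\infty$, then $m(M)=p$.
\item $m(M)\geq p$ for all $M\geq10n(p+1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The relations $\sim_M$ and $\sim_{M+10n}$ coincide on $\mc S$. Let $u_1,\dots,u_m$ represent the classes. A solution $v\sim_Mu_j$ satisfies $v=u_j+o(|u_j|)$, so it belongs to $\mc S$. By Proposition~\ref{pro:tube}, the solutions in $U(u_j,M+5n)$ are then exactly those in the class of $u_j$. Lemma~\ref{lm:additive} gives $p=m$.

(b) The function $m$ is non-decreasing. If $m(10n(p+1))<p$, two consecutive terms of the sequence $m(10nj)$, $j=1,\dots,p+1$, are equal and smaller than $p$. This contradicts (a).
\end{proof}

\section{Formal invariant curves}\label{sec:formal}

Here we prove Theorem~\ref{Theorem3}. Let $F$ be as in its statement, with no infinite family of pairwise disjoint attracting petals. Let $X=\log F$ and let $X_N$ be its $N$-jet. By (\ref{eq:exp}), the fields $X$ and $X_N$ have multiplicity $\mu$ at the origin when $N\geq\mu$.

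\strut

{\em The classes of approximate solutions.-} Let $\mc A_R$ be the set of $R$-solutions of $X_N$ with exponent at least $1/\mu$, where $N>\mu R$. It does not depend on $N$, it decreases with $R$, and Theorem~\ref{th:petal} applies to its elements if $R\geq14n$. By Remark~\ref{rk:disjoint}, for each integer $M\geq7n$ the set $\mc A_{M+7n}$ meets only finitely many classes modulo $\sim_M$.

Let $\mc C_M$ be the set of classes modulo $\sim_M$ that meet every $\mc A_R$. By finiteness, there is $R(M)$ such that all the elements of $\mc A_{R(M)}$ have their class in $\mc C_M$. It follows that the natural maps $\mc C_{M+1}\to\mc C_M$ are surjective.

The sets $\mc C_M$ are the levels of a forest. If their cardinalities were unbounded, there would be infinitely many pairwise incomparable vertices. Realizing each of them by a petal with an error $O(x^{-M})$, where $M$ is its level, we would get infinitely many disjoint petals. So the cardinality of $\mc C_M$ is a constant $p$ for large $M$.

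Fix such an $M$, take $N$ very large, and let $\mc S$ be the set of non-zero solutions of $X_N$ that tend to $0$. It is contained in $\mc A_{R(M+10n)}$, so $m(M+10n)\leq p$. Conversely, each class in $\mc C_M$ contains a $3(M+5n)$-solution $u$ of $X_N$. The set $U(u,M+5n)$ has index one, so it contains a solution $v\sim_Mu$. Hence $m(M)\geq p$. Lemma~\ref{lm:ball}(b) and Proposition~\ref{pro:count}(a) now give $p=\mu-1$.

\strut

{\em Formal solutions.-} We identify $K$ with $\mathbb T^{\rm da}[i]$. Let $\mathbf k$ be the subfield of those elements all of whose monomials lie between $t^{-\eps}$ and $t^\eps$ for every $\eps>0$. It is stable under $\theta=t\,d/dt$. It is also stable under the substitutions $t\mapsto\lambda t$, $\lambda>0$, which commute with $\theta$ and whose common fixed field is $\C$.

Let $\wh K$ be the field of series $\sum_{a\in\R}g_at^{-a}$, with $g_a\in\mathbf k$ and with finitely many terms below any bound on $a$. It is complete for the valuation $\ord$ given by the least $a$ that occurs. We have $\ord g'=\ord g+1$ unless the leading term of $g$ is constant. The translations $T_c=\exp(c\,d/dt)$, now untruncated, are automorphisms of $\wh K$ which preserve leading terms.

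Differentially algebraic transseries are grid-based \cite[Chapter 8]{Hoe1}. Therefore, discarding flat monomials and grouping the others by their exponents, we expand each bounded $g\in K$ as an element of $\wh K$. The coefficients are indeed differentially algebraic: if $g_at^{-a}$ is the leading term, $g_a$ satisfies every polynomial equation over $\C$, with respect to $\theta$, satisfied by $t^ag$, and we can subtract this term and continue.

By a \emph{formal solution} we mean a non-zero $u\in\wh K^n$ of order $\alpha>0$ with $u'=X(u)$. Comparing orders gives $2\alpha\leq\alpha+1\leq\mu\alpha$. So the long truncations of $u$ belong to any given $\mc A_R$, and $u$ defines an element of $\varprojlim\mc C_M$. Every element arises in this way. Indeed, we can choose representatives $u_M\in\mc A_M$ and translate them successively so that $u_{M+1}=u_M+O(t^{-M})$; their expansions then converge to a formal solution. Two formal solutions define the same element only if they are translates of each other: since $T_cu-u$ has order $\alpha+1$ for $c\neq0$, the constant in the relation $\sim_M$ does not depend on $M$. We conclude that there are exactly $\mu-1$ formal solutions up to translation.

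\strut

{\em End of the proof of Theorem~\ref{Theorem3}.-} For $\lambda>0$ and a homomorphism $\chi:\R/\Z\to\C^*$, not necessarily continuous, consider the automorphism of $\wh K$ given by
$$\sigma\Bigl(\sum g_at^{-a}\Bigr)=\sum\chi(a)\,g_a(\lambda t)\,t^{-a}.$$
It commutes with $\theta$ and fixes $t$, so it commutes with $d/dt$. Thus it permutes the $\mu-1$ classes of formal solutions, and $\sigma^e$ fixes all of them, where $e=(\mu-1)!$.

Let $u$ be a formal solution and let $L$ be the closure in $\wh K$ of the field $\C(u_1,\dots,u_n)$. On $L$, each $\sigma^e$ coincides with a translation. Hence the leading term $g_at^{-a}$ of a non-zero element of $L$ is fixed by all the $\sigma^e$, which forces $g_a\in\C$ and $ea\in\Z$. So $L$ is a complete discretely valued field with residue field $\C$, that is, $L=\C((s))$. Therefore $u=\gamma(s)$, where $\gamma$ is an irreducible parametrization of a formal curve. The ideal of this curve consists of the series that vanish at $u$. It is invariant under $X$, which is equivalent to being invariant under $F$.

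It remains to count the formal solutions that lie on a given invariant curve $\G$, with irreducible parametrization $\gamma$. They are the elements $\gamma(s)$, where $s\in\wh K$ is a non-zero solution of $X|_\G$ of positive order, and $\gamma(s)$ determines $s$. Put $q=q_\G$. In a suitable formal parameter,
$$X|_\G=-\tfrac1q\,s^{q+1}(1+\beta s^q)\,\partial/\partial s,$$
and $w=s^{-q}$ satisfies $w'=1+\beta/w$. This equation has the usual formal solution $w=t+\beta\log t+\cdots$, a series in $1/t$ with coefficients polynomial in $\log t$. Every solution of negative order has leading term $t$. A non-zero difference $d$ of two of them satisfies $\ord d'\geq\ord d+2$, so its leading term is a constant, which a translation removes. Hence they form a single class under translation. Taking $q$-th roots, we find exactly $q$ classes of formal solutions on $\G$, distinguished by the leading coefficient of $s$. Summing over $\G$ we obtain $\sum q_\G=\mu-1$. \qed

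\section{Conclusion}\label{sec:conclusion}

We now prove Theorems~\ref{Theorem1} and~\ref{Theorem2}, in more precise forms. Since $F$ and $F^{-1}$ have the same multiplicity, only attracting petals need to be considered.

\begin{theorem}
Let $F$ have an isolated fixed point of multiplicity $\mu\geq2$ at $0\in\C^n$. Then $F$ has $\mu-1$ attracting petals, each of them tangent to a direction and with orbits of size $j^{-\alpha+o(1)}$ for some $\alpha\in(1/\mu,2n]$. Orbits in different petals satisfy (\ref{eq:separated}) with $M=10n\mu$.
\end{theorem}

\begin{proof}
Put $R=M+7n$ and $N=\mu R$, and write $F$ as in (\ref{eq:normal}). Since $N\geq\mu$, the map $G=S\circ\Exp X$ also has a fixed point of multiplicity $\mu$. The field $X$ is tangent to the coordinate subspace $V=\ker(S-I)$, so the components of $G-\id$ transverse to $V$ vanish on $V$. Their differential in the transverse variables is invertible, hence they generate the ideal of $V$. Together with (\ref{eq:exp}), this shows that $X|_V$ has an isolated zero of multiplicity $\mu$.

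By Lemma~\ref{lm:ball} and Proposition~\ref{pro:count}(b), applied in $V$, there are $\mu-1$ solutions of $X|_V$ with exponents in $(1/\mu,2n]$ which are pairwise inequivalent modulo $\sim_M$. Each of them satisfies $Su=u$ and $|u|^N=O(t^{-R})$. The result follows from Theorem~\ref{th:petal} and Remark~\ref{rk:disjoint}.
\end{proof}

Let now $F=\id+P+\cdots$ and $\Lambda$ be as in Theorem~\ref{Theorem2}, and assume that no curve of fixed points is tangent to a direction of $\Lambda$. Every line in the tangent cone of an analytic germ is tangent to a curve in that germ, so $\Lambda$ does not meet the tangent cone of $\Fix(F)$. Choose an open semialgebraic neighbourhood of $\Lambda$ in $\mathbb P^{n-1}$ whose closure misses this tangent cone and the other characteristic directions. Let $W\subset\C^n\setminus\{0\}$ be the cone over it, and put $G=F-\id$. There are constants $c,C>0$ and an integer $\nu\geq2$ such that, for $z\neq0$ small,
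\begin{equation}\label{eq:cone}
c|z|^\nu\leq|G(z)|\leq C|z|^2\ \text{ on }\overline W,\qquad\operatorname{dist}(G(z),\C z)\geq c|G(z)|\ \text{ on }\partial W.
\end{equation}
The first inequality is that of {\L}ojasiewicz. The last one holds because $\partial W$ contains no characteristic direction.

Fix a small $r>0$. For $\eps>0$ small enough, (\ref{eq:cone}) shows that the zeros of $G+\eps\id$ in $W\cap\{|z|<r\}$ form a compact analytic set, hence a finite one. Their number $\mu_\Lambda$, counted with multiplicity, does not depend on $\eps$. When the fixed point is isolated, the numbers $\mu_\Lambda$ add up to $\mu-1$.

\begin{theorem}
In this situation $\mu_\Lambda\geq k$, and $F$ has $\mu_\Lambda$ pairwise disjoint attracting petals tangent to directions of $\Lambda$.
\end{theorem}

\begin{proof}
Assume that $[e_1]\in\Lambda$, with $P(e_1)=\lambda e_1$. For small $\delta$, adding $\delta z_1^{k+1}e_1$ to $G$ creates no zeros of $G+\eps\id$ on $\partial W\setminus\{0\}$ or on $\overline W\cap\{|z|=r\}$, for any small $\eps$. So it does not change the number $\mu_\Lambda$. Put $P_\delta=P+\delta z_1^{k+1}e_1$. After the substitution $z=\eps^{1/k}w$, the zeros are given by
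$$P_\delta(w)+w=O(\eps^{1/k}).$$
The left-hand side vanishes at the $k$ points $\zeta e_1$ with $\zeta^k=-1/(\lambda+\delta)$. The eigenvalues of its differential there are $-k$ and numbers $1-\beta_j/(\lambda+\delta)$, with $\beta_j$ independent of $\delta$. For generic $\delta$ these zeros are simple, so they persist for small $\eps$. Hence $\mu_\Lambda\geq k$.

Put $M=10n(\mu_\Lambda+1)$, $R=M+7n$ and $N=\nu R$, and let $X$ be the $N$-jet of $\log F$. By (\ref{eq:exp}) and (\ref{eq:cone}) we have $X=G+o(|G|)$ on $\overline W$. So the inequalities (\ref{eq:cone}) hold near $0$, with other constants, for all convex combinations of $G$ and $X$. Consider
$$U=\{z\in K^n\,:\,z\in W,\ t^{-2}<|z|<t^{-1/\nu}\}.$$
Let $\mc E$ be the set of pairs $(z,w)$ such that, if $t^{-3}<|z|<t^{-1/(2\nu)}$, then
$$|w+\sigma z/t|\leq|z|/(t\log t)\quad\text{for some }\sigma\in H\text{ with }1/(3\nu)\leq\sigma\leq4.$$
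This set is closed and has convex fibres. It contains $(z,z')$: take $\sigma=-t|z|'/|z|$ and apply (\ref{eq:derivative}) to $z/|z|$. So $\mc E$ is an envelope.

For $z\in\overline U$, the vectors in $\mc E(z)$ have length comparable to $|z|/t$ and make an angle $o(1)$ with $\C z$. By (\ref{eq:cone}), the vector $X(z)$ is much shorter when $|z|=t^{-2}$ and much longer when $|z|=t^{-1/\nu}$, and its angle with $\C z$ is bounded below when $z\in\partial W$. Thus $\mc E$ avoids $X$ on $\partial U$. Using the selection $z\mapsto-z/t$, and then the linear homotopy from $X$ to $G$, we get
$$\ind(U)=\deg(X+\id/t,U_t)=\deg(G+\id/t,U_t)=\mu_\Lambda.$$
For the last equality, note that by (\ref{eq:cone}) all the zeros counted in $\mu_\Lambda$, with $\eps=1/t$, lie in $U_t$.

Let $u$ be a solution in $U$ and let $[v]$ be its limit direction. By (\ref{eq:exponent}) we have $X(u)\wedge u=o(|X(u)|\,|u|)=o(|u|^{k+2})$, so $P(v)\wedge v=0$ and $[v]\in\Lambda$. Conversely, a non-zero solution that tends to $0$ along a direction of $\Lambda$ has exponent in $[1/(\nu-1),1]$, by Lemma~\ref{lm:ball}(a), (\ref{eq:exponent}) and (\ref{eq:cone}), so it lies in $U$. Hence $U$ satisfies the hypotheses of Proposition~\ref{pro:count}, and it contains $\mu_\Lambda$ solutions that are pairwise inequivalent modulo $\sim_M$. They satisfy $|u|^N\leq t^{-R}$, and Theorem~\ref{th:petal} and Remark~\ref{rk:disjoint} provide the petals.
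\end{proof}

\end{document}
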